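\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{mainthm}{Theorem}
\newtheorem*{maincor}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\dega}{\widehat{\deg}\,}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{Arithmetic Volumes of Moduli Spaces of Vector Bundles of Arbitrary Rank}
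\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the arithmetic self-intersection of the theta bundle, with its Quillen metric, on the moduli space of bundles of any rank $r$ and trivial determinant over a curve with good reduction. The answer is a sum over the irreducible representations of $\SU(r)$, an arithmetic counterpart of Witten's volume formula. It implies that for a general bundle the arithmetic Bogomolov inequality can be improved by a term asymptotic to $(g-1)r\log r/12$.
\end{abstract}
\maketitle

\section*{Introduction}

Gillet \cite{Gi} extended the arithmetic intersection theory of \cite{GS} to Deligne--Mumford stacks so that it would apply to moduli problems. One then wants to know the resulting numbers. For Shimura varieties, whose volumes are special values of $L$-functions, they involve the derivatives of these functions; see \cite{KRY} and \cite{BBK}. Moduli spaces of vector bundles on a curve also have volumes given by zeta values, although they are not locally symmetric. In this paper we compute their arithmetic volumes.

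Let $C$ be a smooth proper curve of genus $g\ge2$ over the ring of integers $\cO_K$ of a number field. As $K$ varies, such curves are Zariski dense in moduli \cite{MB}. Let $M$ be the moduli scheme of semistable bundles on $C$ of rank $r\ge2$ and trivial determinant. We recall some facts about it.
\begin{enumerate}
\item $M$ is projective over $\cO_K$, of relative dimension $d=(r^2-1)(g-1)$. The determinant of cohomology gives an ample $\Q$-line bundle $\Theta$ on $M$.
\item A complex point of $M$ is represented by a flat unitary bundle. The Quillen metrics of these bundles form a continuous semipositive metric on $\Theta$, whose curvature on the stable locus is the Atiyah--Bott form \cite{ZT}. Hence $M$ has a normalized height
\[
h(M)=\frac{\dega\widehat c_1(\overline\Theta)^{d+1}}{[K:\Q]\,(d+1)\deg_\Theta(M_K)} .
\]
\item The irreducible representations of $\SU(r)$ are indexed by sequences of integers $n=(n_1>\dots>n_r)$ up to translation, and have dimensions $d_n=\prod_{i<j}(n_i-n_j)/(j-i)$. By Witten's formula \cite{Wi}, the degree $\deg_\Theta(M_K)$ is an elementary factor times $\sum_nd_n^{2-2g}$.
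\end{enumerate}

For positive integers $x,y$ put
\[
A(x)=\sum_{m\ge1,\ m\ne x}\frac{\log(m/x)}{m^2-x^2},\qquad
B(x,y)=\frac{(x+y)\log(x+y)-x\log x-y\log y}{2xy(x+y)},
\]
and let
\[
W(n)=\sum_{i<j}A(n_i-n_j)-\sum_{i<j<l}B(n_i-n_j,\,n_j-n_l).
\]

\begin{mainthm}
For all $r\ge2$ and $g\ge2$, and every smooth proper curve of genus $g$ over $\cO_K$,
\[
h(M)=h_{g,r}:=\frac{g-1}{\pi^2}\cdot\frac{\sum_nd_n^{2-2g}\,W(n)}{\sum_nd_n^{2-2g}} .
\]
\end{mainthm}

In particular no invariant of the curve, such as its Faltings height, appears.

The height of a point of $M$ is the arithmetic second Chern number of the corresponding bundle. The arithmetic Bogomolov inequality of Miyaoka, Moriwaki \cite{Mo} and Soul\'e \cite{So} says that this number is nonnegative. For a general bundle we obtain more.

\begin{maincor}
As $r\to\infty$ we have $h_{g,r}\sim\frac1{12}(g-1)\,r\log r$, uniformly in $g$. For every $\eps>0$ there is a hypersurface $Z\subset M_K$ with the following property. Let $L/K$ be finite, and let $\overline E$ be a Hermitian bundle of rank $r$ on $C_{\cO_L}$ with trivial Hermitian determinant. If $E_L$ is semistable and its moduli point is not in $Z$, then
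\[
\dega\widehat c_2(\overline E)\ge[L:\Q]\,(h_{g,r}-\eps).
\]
\end{maincor}

The proof takes place on the stack of stable curves over $\Z$. We attach a height both to smooth curves and to maximally degenerate ones, and show that it is constant. The reason is that the Quillen metric is flat along isomonodromic deformations. This reduces the problem to parabolic bundles on a line with three marked points. In rank two these are rigid. In rank $r$ they have $(r-1)(r-2)/2$ moduli, their metrics are not explicit, and the curve cannot be degenerated further. To get around this we add a fourth point, with a pseudo-reflection as monodromy, and let it collide with each of the other three. This yields integral equations for the unknown height. Their kernel is the height of a hypergeometric equation, and they can be solved by Fourier series.

Several ingredients come from elsewhere. Our plumbing construction is a metric version of the sewing of conformal blocks \cite{TUY}. The renormalized metric for parabolic bundles is a form of the action studied by Meneses and Takhtajan \cite{MT}. We use Fekete determinants as in \cite{BeBo}, and functions on Okounkov bodies as in \cite{WN} and \cite{BC}. The hypergeometric height has the shape of the semiclassical three-point functions of Liouville and Toda theory \cite{ZZ}, \cite{FL}. The closest arithmetic result that we know in the literature is the formula of Andreasson and Berman \cite{AB} for the canonical height of a line with three weighted points.

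Section 1 concerns the Quillen metric, and section 2 generalized theta functions near a degenerate curve. In section 3 we prove that the height is independent of the curve. Section 4 treats the line with three points, and in section 5 we deduce the theorem and the corollary. We do not treat curves with bad reduction or bundles of nonzero degree.

Throughout, $T$ is the diagonal torus of $\SL_r$ and $\mathfrak t=\{a\in\R^r:\sum a_i=0\}$. We write $Q\subset P\subset\mathfrak t$ for the root and weight lattices, $\Phi\supset\Phi^+$ for the roots and positive roots, and $\omega_m$ for the fundamental weights, with $\omega_0=\omega_r=0$. The alcove is
\[
\cA=\{a\in\mathfrak t:a_1\ge\dots\ge a_r\ge a_1-1\},
\]
and $a^*=(-a_r,\dots,-a_1)$. The letter $E$ denotes an $\SL_r$-bundle, and its frames have determinant one.

\section{The Quillen metric on the theta bundle}

\subsection{Basic properties}
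Let $V$ be a bundle of rank $m$ on a family of nodal curves, and let $\cD(V)$ be the determinant of its cohomology. Put
\[
\Theta(V)=\cD(V)^{-1}\otimes\cD(\det V)\otimes\cD(\cO)^{m-1}.
\]
Over $\C$, a smooth Hermitian metric $h$ on $V$ gives a Quillen metric $\|\ \|_h$ on $\Theta(V)$, which does not depend on the metric of the curve. We call $h$ \emph{radial} in a holomorphic frame $(e_i)$ and a coordinate $z$ if the frame is orthogonal and $\log|e_i|=\chi_i(\log|z|)$, with $\sum\chi_i=0$. We use the following standard facts.
\begin{enumerate}
\item[(Q1)] The first Chern form of $\|\ \|_h$ is the fibre integral of $c_2(V,h)$ \cite{BGS}.
\item[(Q2)] Let $h'=h(e^{2X}\cdot,\cdot)$ with $\operatorname{tr}X=0$. Then $\log\|\ \|_{h'}-\log\|\ \|_h$ is the integral of a locally defined Bott--Chern form \cite{BGS}. By the convexity of Donaldson's functional \cite{Do}, it is at most $-\int\operatorname{tr}(X\frac i{2\pi}F_h)$, where $F_h$ is the curvature.
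\item[(Q3)] If $h$ varies only on an annulus, a disc or a sphere, where it stays radial in a fixed frame, then $\|\ \|_h\exp(\frac12\int|\chi'(x)|^2dx)$ is constant. This is the abelian case of the anomaly formula.
\item[(Q4)] The metric extends continuously to the nodal fibres \cite{BB}. Hence (Q1) and (Q2) hold there too.
\end{enumerate}

If $\widetilde V$ is the pull-back of $V$ to the normalization, the normalization sequence gives $\Theta(V)\simeq\Theta(\widetilde V)$. For $F$ of rank $k$ we also have
\[
\Theta(E\otimes F)\simeq\Theta(E)^k\otimes\Theta(F^{\oplus r}).
\]
Indeed $\det E$ is trivial, and locally on the base $F$ is obtained from $\cO^k$ by elementary modifications at smooth points. These isomorphisms are normalized to be the obvious ones for $V=\det V\oplus\cO^{m-1}$ and for $E=\cO^r$.

\begin{lemma}\label{isom}
Both isomorphisms are isometries.
\end{lemma}
\begin{proof}
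Fix the Hermitian bundle $\det V$, respectively $F$. The logarithm of the norm of the isomorphism is independent of the metric on $V$, respectively $E$, by (Q2). It is pluriharmonic in families by (Q1). Two bundles with the same rank and determinant are isomorphic away from finitely many smooth points. So they lie in a family parametrized by a product of Schubert varieties in affine Grassmannians of the special linear group. This base is connected and projective, so the function is constant.
\end{proof}

\subsection{Parabolic bundles}
Consider a smooth complex curve with marked points $p$, each with a local coordinate $z$. Let $\mathrm{Bun}$ be the stack of $\SL_r$-bundles with a full flag $E^1\subset\dots\subset E^r$ at each $p$. For $k\ge0$ and weights $\lambda=(\lambda_p)$ in $P$, put
\[
\cL_{k,\lambda}=\Theta^k\otimes\bigotimes_{p,i}(E_p^i/E_p^{i-1})^{-\lambda_{p,i}} .
\]
Here the $\lambda_{p,i}$ are made integral by a common translation. We usually omit the index $p$. Scalar products of weights are then summed over the marked points.

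\begin{defn}
A \emph{test point} $y$ of weight $a=(a_p)$, with $a_p\in\cA$, consists of a bundle $E$, a metric $h$ of determinant one away from the marked points, and a holomorphic frame $e$ near each marked point in which $h$ is radial with $\chi(x)=ax$. The frames define the flags $E^i=\la e_1,\dots,e_i\ra$.
\end{defn}

Choose a smooth convex function $\kappa$ with $\kappa(x)=0$ for $x\le-1$ and $\kappa(x)=x$ for $x\ge1$. Put
\[
\kappa_\eps(x)=\log\eps+\kappa(x-\log\eps),\qquad\ell_\eps=\int\kappa_\eps\kappa_\eps''=\log\eps+O(1).
\]
Replacing $ax$ by $a\kappa_\eps(x)$ gives a smooth metric $h_\eps$. We define
\[
\log\|\ \|_y=\log\|\ \|_{h_\eps}-\tfrac12|a|^2\ell_\eps .
\]
By (Q3) this is independent of $\kappa$ and of small $\eps$. If $s$ is a section of $\cL_{k,\lambda}$, the frames turn its value into an element of $\Theta(E)^k$. We write $|s|(y)$ for the norm of this element. If $\lambda=ka$, replacing $z$ by $cz+\cdots$ multiplies $|s|(y)$ by $|c|^{k|a_p|^2/2}$.

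The test points for which $h$ is flat correspond to $\SU(r)$-local systems with an orthonormal eigenbasis of each local monodromy. They form a compact space $\cK$, on which $|s|$ is continuous. Let $\cK_a$ be the part of weight $a$, and put $\|s\|_a=\sup_{\cK_a}|s|$.

At one marked point we shall sometimes restrict the weight to the segment $\eta\omega_1$, $0<\eta<1$. We then call it a \emph{Pieri point}. We call $a$ \emph{generic} if its other components are interior to $\cA$ and it avoids the finitely many hyperplanes on which strictly semistable parabolic bundles can occur. Every stable parabolic bundle carries a unique flat metric of the above kind \cite{MS}, \cite{Si}.

\begin{lemma}\label{extremal}\mbox{}
\begin{enumerate}
\item Suppose that $a$ is generic, or that $g\ge2$ and there are no marked points. If $s$ is a section of $\cL_{k,ka}$, then $|s|(y')\le\|s\|_a$ for every test point $y'$ of weight $a$.
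\item Let $y(a)$ be a smooth family of flat test points of generic weight $a$ on a fixed bundle with flags. Fix generators of the lines $E^i/E^{i-1}$, and let $\exp(-\beta_i)$ be the modulus of the ratio of $e_i$ to the generator. Then for $0\ne\xi\in\Theta(E)$,
\[
d\big(\la a,\beta\ra-\log\|\xi\|_{y(a)}\big)=\la\beta,da\ra .
\]
\item Let $a_0$ be generic and $\eps>0$. If $a,a'$ are near enough to $a_0$, then $\|s\|_a\le e^{\eps k}\|s\|_{a'}$ for all $k$, all $\lambda\in k\cA$ and all sections $s$ of $\cL_{k,\lambda}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $y,y'$ have weights $a,a'$ and the same bundle with flags, with $y$ flat. Write $e'=e\,G(z)$, and let $u$ be the diagonal of the triangular matrix $G(0)$. At a Pieri point, first change both frames by unitary matrices within the block of equal weights, so that this block of $G(0)$ is diagonal. Put $b=-\log|u|$ and $\delta=\sup|G-u|$.

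The curvature of $h_\eps$ is supported where $\kappa_\eps''\ne0$. There $-\frac i{2\pi}F_{h_\eps}$ is $\operatorname{diag}(a)$ times the probability measure $\kappa_\eps''\,dx\,d\arg z/2\pi$. In an $h_\eps$-orthonormal frame, the entry $G_{ij}$ is multiplied by a factor of size $\eps^{a_i-a_j}$. So, as long as $|a'-a|\log\eps$ is bounded, the endomorphism comparing $h_\eps$ with $h'_\eps$ on this support is
\[
X=\operatorname{diag}\big((a'-a)\kappa_\eps+b\big)+O(\delta\eps^c)
\]
for some $c>0$. Now (Q2) gives
\begin{equation}\label{tangent}
\log\|\xi\|_{y'}-\log\|\xi\|_y\le\la a,b\ra-\tfrac12|a'-a|^2\ell_\eps+O(\delta\eps^c).
\end{equation}
For $a'=a$, let $\eps\to0$. The change of frame multiplies $|s|$ by $e^{-k\la a,b\ra}$, so $|s|(y')\le|s|(y)$. This proves (1) for stable bundles. The general case follows, because these are dense unless $s=0$. For (2), take $\eps=|a'-a|$ in \eqref{tangent}, note that $\delta=O(|a'-a|)$, and then exchange $a$ and $a'$. We get $d\log\|\xi\|_{y(a)}=\la a,d\beta\ra$.

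For (3), note that stability is constant near $a_0$. Thus each point of $\cK_a$ lies over the same bundle with flags as a point of $\cK_{a'}$. The two values of $|s|$ differ by a factor $|u^\lambda|c^k$, with $u$ and $c$ independent of $s$. We claim that $(|u|,c)\to1$ uniformly as $a,a'\to a_0$. To see this, pass to convergent sequences in $\cK$. The stack of stable bundles is separated, so the two limits lie over the same bundle, and its flat metric is unique.
\end{proof}

\subsection{Plumbing}
A stable curve $C_0$ is \emph{maximally degenerate} if each component of its normalization $\widetilde C$ is a line with three special points. We place these at $0,1,\infty$, with coordinates $z,z-1,1/z$. Thus $C_0$ is defined over $\Z$. At each node we glue discs on the two branches by $zw=q$. The resulting curves $C_q$ form a chart of the moduli stack over a polydisc, with one variable $q$ for each node. We use multi-index notation in the nodes.

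A bundle $\widetilde V$ on $\widetilde C$, with holomorphic frames on these discs, glues to a bundle $V_q$ on $C_q$.

\begin{lemma}\label{flat}
There is a unique holomorphic isomorphism $\Theta(V_q)\simeq\Theta(\widetilde V)$ which is the canonical one at $q=0$ and is an isometry for all metrics that make the frames orthonormal. It is holomorphic in families of framed bundles with fixed framed determinant.
\end{lemma}
\begin{proof}
For such metrics the forms $c_2$ are supported outside the discs, where the two families agree. By (Q1) and (Q4), the line of homomorphisms therefore has a flat metric. By lemma \ref{isom} it has a section of norm one along $q=0$, which we extend by parallel transport. The result is independent of the metric by (Q2).
\end{proof}

By uniqueness this isomorphism is compatible with the isomorphism for $E\otimes F$. Suppose that metrics $h$ on $V_q$ and $\tilde h$ on $\widetilde V$ agree outside the necks and discs, and are radial on them. Then (Q3) gives
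\begin{equation}\label{neck}
\|\ \|_h\exp\Big(\frac12\int_{\rm necks}|\chi'|^2\Big)=\|\ \|_{\tilde h}\exp\Big(\frac12\int_{\rm discs}|\tilde\chi'|^2\Big).
\end{equation}

Let $\widetilde E$ have frames $e,e'$ on the two branches of each node, and glue by $e'_i=t_ie_i$, with one $t\in T$ for each node. By lemma \ref{flat}, a section $\sigma$ of $\Theta^k$ over the family gives a holomorphic function $\tau_\sigma(t,q)$ with values in the fixed line $\Theta(\widetilde E)^k$. The same holds if there are marked points with frames.

Now let $y$ be a test point on $\widetilde C$ with weights $a$ and $a^*$ on the two branches. We number the second frame backwards, so that $|e'_i|=|w|^{-a_i}$. If $|t|=|q|^{-a}$, the metrics glue to a test point $y_{t,q}$ on $C_q$. By \eqref{neck},
\begin{equation}\label{glue}
|\sigma|(y_{t,q})=|q|^{k|a|^2/2}\,\|\tau_\sigma(t,q)\|_y .
\end{equation}
Every flat test point on $C_q$ arises in this way from a flat $y$.

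\section{Generalized theta functions on stable curves}

\subsection{The Verlinde sheaves}
In this section and the next, $\Mb$ is one of two stacks over $\Z$:
\begin{enumerate}
\item[(I)] $\Mb_g$, with $g\ge2$;
\item[(II)] $\Mb_{0,4}$, with fixed generic rational weights $a_p$ at the marked points, one of which is a Pieri point. We assume that stable bundles of this weight exist.
\end{enumerate}
The level $k$ runs over the multiples of a sufficiently divisible integer. On the relative stack $\mathrm{Bun}$, which is smooth over $\Mb$, consider
\[
\cL_k=\cL_{k,ka}\otimes\bigotimes_p\psi_p^{k|a_p|^2/2},
\]
where $\psi_p$ is the cotangent line at $p$. The twist makes $|s|(y)$ independent of the coordinates. Let $\cV_k$ be the direct image of $\cL_k$, and let $N$ be its rank. Over $\C$ it is the vector bundle of conformal blocks, and its formation commutes with base change \cite[Theorem 1.7]{BF}. Over $\Z$ it is reflexive, since $\mathrm{Bun}$ is smooth. It is coherent, since locally it embeds in a free sheaf by evaluation at finitely many bundles. So $\det\cV_k$ is a line bundle on $\Mb$.

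We consider two kinds of $\cO_K$-points $C_0$ of $\Mb$: maximally degenerate curves, and, in case (I), smooth curves. Let $\lambda$ assign a weight to each node. Let $R_{k,\lambda}$ be the $\cO_K$-module of sections of $\cL_k$ on $\mathrm{Bun}(\widetilde C)$, twisted by $\lambda$ and $\lambda^*$ on the two branches of each node. It vanishes unless $\lambda\in k\cA$. Put $R_k=\bigoplus_\lambda R_{k,\lambda}$ and $R=\bigoplus_kR_k$. For smooth $C_0$ there is no $\lambda$, and $R$ is the section ring of $M$. The algebra $R_K$ is a finitely generated domain. In the degenerate case this follows from \cite{MY}, by taking torus invariants in a tensor product.

The Peter--Weyl and Borel--Weil theorems, applied to the gluing matrices, decompose the fibre of $\cV_k$ at $(C_0)_K$ as $\bigoplus_\lambda R_{k,\lambda}\otimes K$. If $\sigma$ lies in the summand indexed by $\lambda$, then $\tau_\sigma(t,0)=s\,t^\lambda+(\text{lower weights})$, where $s$ is the corresponding element of $R_{k,\lambda}\otimes K$. We use this to identify $\det\cV_k|_{C_0}\otimes K$ with $\det R_k\otimes K$.

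For a node $e$ put
\[
\mu_e=\sum_\lambda\frac{|\lambda_e|^2}{2k}\operatorname{rk}R_{k,\lambda}.
\]
By factorization this depends only on the boundary divisor $D$ to which $e$ belongs. Define the $\Q$-line bundle $\cN_k=\det\cV_k\otimes\cO(-\sum\mu_DD)$.

\begin{lemma}\label{small}
The class of $\cN_k$ in the finite dimensional space $\mathrm{Pic}(\Mb)\otimes\R$ is $O(N)$.
\end{lemma}
\begin{proof}
The fibres of $\Mb$ over $\Z$ are geometrically irreducible, so we may work over $\C$. Put $w(\lambda)=\la\lambda,\lambda+2\rho\ra/2(k+r)$, where $\rho=\sum\omega_m$. By \cite[Theorem 3]{MOP} and \cite{Fak}, the first Chern class of the conformal blocks, before our twist, is the sum of three terms. The first is $-Nk(r^2-1)/2(k+r)$ times the Hodge class. The second is $-N\sum_pw(ka_p)\psi_p$. The third is the boundary divisor with coefficients $\sum_\lambda w(\lambda_e)\operatorname{rk}R_{k,\lambda}$. It remains to note that $w(\lambda)=|\lambda|^2/2k+O(1)$ on $k\cA$.
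\end{proof}

We shall use determinantal sections. Let $F$ be a bundle of rank $k$ on $\widetilde C$. At each special point choose a basis $f_1,\dots,f_k$ of its fibre and integers $0\le m_j\le r$. Consider the subsheaf of $E\otimes F$ formed by the sections whose values lie in $\bigoplus_jE^{m_j}\otimes f_j$. If it has Euler characteristic zero on each component, its determinant of cohomology defines a \emph{theta section} of level $k$ and weight $\sum_j\omega_{m_j}$. Products of theta sections are theta sections. By strange duality (\cite{MO}, and \cite{Ou} in the parabolic case), theta sections span $R_\C$.

An elementary modification of $F$ exchanges the values $m_j=0$ and $m_j=r$. So for a theta section in $R$ we may assume that the integers on the two branches of a node are $m_j$ and $r-m_j$.

\subsection{Good lifts}
Let $C_0$ be maximally degenerate.

\begin{defn}
A section $\sigma$ of $\cV_k$ over the polydisc is \emph{good of weight $\lambda$} if, for every framed $\widetilde E$, each monomial $t^mq^n$ of $\tau_\sigma$ satisfies at every node
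\[
m\in\lambda+Q,\qquad n+\la\lambda-m,a\ra\ge0\quad\text{for all }a\in\cA .
\]
We call $\sigma$ a \emph{good lift} of its coefficient of $t^\lambda q^0$, which lies in $R_{k,\lambda}\otimes\C$.
\end{defn}

The condition says that $t^{-\lambda}\tau_\sigma$ is a power series in the variables $x_i=t_{i+1}/t_i$ and $x_0=qt_1/t_r$, whose product is $q$. Hence products of good lifts are good lifts. For a good lift $\sigma$ of $s$, formula \eqref{glue} becomes
\begin{equation}\label{gauss}
|q|^{|\lambda|^2/2k}\,|\sigma|(y_{t,q})=|q|^{\frac k2|a-\lambda/k|^2}\,\|t^{-\lambda}\tau_\sigma\|_y .
\end{equation}
Here $|x_i|\le1$ for all $i$. The set where $|x_i|\le1$ and $|q|$ has a fixed nonzero value is compact in the variables $(t,q)$. By the maximum principle, the last factor of \eqref{gauss} is therefore bounded for $y\in\cK$ and $q$ small. As $q\to0$ it tends to $|s|(y)$, uniformly when $a$ stays in a compact subset of the interior of $\cA$.

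\begin{prop}\label{good}
Every element of $R_{k,\lambda}\otimes\C$ has a good lift.
\end{prop}
\begin{proof}
It suffices to treat a theta section. Extend the bases $f_j$ to frames on the discs. Glue $\widetilde V=\widetilde E\otimes F$ by an element $\mathbf t=(t^{(1)},\dots,t^{(k)})$ of $T^k$ at each node, where $t^{(j)}$ acts on $\widetilde E\otimes f_j$. Impose the given conditions at the marked points. The resulting bundle on $C_q$ has Euler characteristic zero. Fix a generator of $\cD(\det V_q)\otimes\cD(\cO)^{rk-1}$; this line does not depend on $\widetilde E$ or $\mathbf t$. The canonical section is then a holomorphic function $\theta(\mathbf t,q)$ with values in $\Theta(\widetilde V)$.

For $\nu\in Q^k$, the frames $z^\nu e$ and $w^{-\nu}e'$ define a modification of $\widetilde V$ with the same determinant. For $q\ne0$ it gives the same bundle on $C_q$ when glued by $\mathbf tq^{-\nu}$. This change of frame adds $\nu x$ to $\chi(x)$. By \eqref{neck} it therefore multiplies $\theta$ by a constant times $\mathbf t^\nu q^{-|\nu|^2/2}$. The new function is holomorphic at $q=0$ for fixed $\mathbf tq^{-\nu}$. Hence every monomial $\mathbf t^{\mathbf m}q^n$ of $\theta$, with $\mathbf m\in P^k$, satisfies
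\[
n+\la\mathbf m,\nu\ra+\tfrac12|\nu|^2\ge0\qquad(\nu\in Q^k).
\]
Suppose that $\mathbf m_j\in\omega_{m_j}+Q$ for all $j$, and take $\nu_j=\omega_{m_j}-\mathbf m_j$. For $a\in\cA$ the vertex $\omega_{m_j}$ is a point of $\omega_{m_j}+Q$ nearest to $a$. So
\begin{equation}\label{cone}
n\ge\tfrac12\sum_j\big(|\mathbf m_j|^2-|\omega_{m_j}|^2\big)\ge\sum_j\la\mathbf m_j-\omega_{m_j},a\ra .
\end{equation}

Put $t^{(j)}=u_jt$ with $u_j^r=1$. Then $\theta$ is the function $\tau$ of a section of $\cV_k$, namely the determinantal section of the bundle obtained by gluing $F$ with $u$. Average these sections against $\prod u_j^{-m_j}$. Only the monomials considered in \eqref{cone} survive, so the average is good of weight $\lambda=\sum\omega_{m_j}$.

To find its leading term, expand the determinant of the gluing conditions at $q=0$. For arbitrary $u_j\in\C^*$ this gives
\begin{equation}\label{expand}
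\sum_I\pm\,\theta_I\prod_{(i,j)\in I}t_iu_j .
\end{equation}
Here $I\subset[1,r]\times[1,k]$, and $\theta_I$ belongs to the subsheaf in which the coordinates outside $I$ vanish on the first branch and those in $I$ vanish on the second. After averaging, the coefficient of $t^\lambda$ comes from those $I$ whose $j$-th column is an initial segment of length congruent to $m_j$ modulo $r$. One of these terms is the given theta section. The others differ from it by columns of length $0$ or $r$. They transform by different characters when the $f_j$ on one branch are rescaled, so a linear combination isolates the given one.
\end{proof}

\subsection{Integral structures}
Let $R'\subset R$ be the subalgebra of elements that are $\overline\Z$-linear combinations of theta sections defined over $\overline\Z$. Then $R'_K=R_K$.

\begin{prop}\label{integral}\mbox{}
\begin{enumerate}
\item $\det R'_k\subset\det\cV_k|_{C_0}\subset\det R_k$.
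\item For each generic rational weight $a$ at the nodes there is an integer $b>0$ such that $bR_{k,ka}\subset R'$ for all $k$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Given an integral theta section, glue $F$ with indeterminate units $u_j$. Lift the resulting bundle to the formal neighbourhood of $C_0$ in $\Mb$; there is no obstruction. Take the coefficient of $\prod u_j^{m_j}$ in its determinantal section. This is an integral formal section of $\cV_k$. By \eqref{expand}, its restriction to $C_0$ is the given theta section, up to sign, plus terms of lower weight. Taking exterior products gives the first inclusion.

A local section of $\det\cV_k$ defines an alternating section of $\cL_k^{\boxtimes N}$ on the $N$-fold fibre power of $\mathrm{Bun}$. This is clear where $\cV_k$ is locally free, and it extends over the complement, which has codimension two. Restrict to $C_0$ and take the coefficient of $\prod_jt_j^{\lambda_j}$, where each $\lambda$ occurs $\operatorname{rk}R_{k,\lambda}$ times among the $\lambda_j$. This coefficient is integral, which gives the second inclusion.

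(2) We first show that at each semistable bundle over $\overline{\mathbb F}_p$ some theta section of weight proportional to $a$ is nonzero. Without marked points this is the criterion of Faltings \cite{Fal}, \cite{Se}: a semistable bundle has no cohomology after tensoring with a suitable nonzero bundle.

On a line with three points, choose a weight $a'$ near $a$ with denominator $n$ prime to $p$. Let $f:Y\to\mathbb P^1$ be the Fermat cover, of degree $n^2$. Let $E_Y$ be the modification of $f^*E$ generated by the $\varpi^{-na'_i}e_i$, where $\varpi$ is a uniformizer on $Y$. It is semistable, because its Harder--Narasimhan filtration descends. Choose $G$ with $H^*(E_Y\otimes G)=0$. Near a special point with reduced fibre $D$, we have
\[
f_*(E_Y\otimes G)=\sum_ie_i\otimes f_*G(na'_iD).
\]
The $i$-th of these direct images has colength $k(a'_1-a'_i)$ in the first, where $k=n^2\operatorname{rk}G$. So we get a nonvanishing theta section of weight $ka'$. Since $a$ is a rational convex combination of such $a'$, a product of these sections has weight proportional to $a$.

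The bundles $F$ and their bases lift to rings of integers. For this, lift locally, and then extend over the regular arithmetic surface. The semistable stack is quasi-compact. Hence, after enlarging $K$, there is a finite set of integral theta sections which has no common zero on it and generates $\bigoplus_kR_{k,ka}\otimes K$. Let $R''$ be the $\cO_K$-algebra they generate.

We claim that $\bigoplus_kR_{k,ka}$ is integral over $R''$. Let $\mathfrak o\supset R''$ be a discrete valuation ring of the common fraction field. After a finite extension, its generic point is given by a semistable bundle and a vector $\ell$ in the dual of the polarizing line. The bundle has semistable reduction \cite{La}, \cite{MS}, \cite{Yo}. One of our theta sections generates its line there, so $\ell$ is integral. Thus every integral section takes an integral value on $\ell$, which proves the claim. As $R''$ is excellent, the extension is finite. It is an equality after tensoring with $\Q$, so $b$ exists.
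\end{proof}

\section{The height does not depend on the curve}

\subsection{The height of a stable curve}
We first record an elementary bound. Let $f$ be a nonzero integral polynomial function on $\SL_r$ which transforms under upper triangular matrices by a weight $\lambda$. Then
\begin{equation}\label{liouville}
\sup_{\SU(r)}|f|\ge c^{-|\lambda|},
\end{equation}
where $c$ depends only on $r$. Indeed, by Cauchy's inequality $|f|\ge1$ at some lower unipotent matrix with entries of modulus at most one, and we apply Gram--Schmidt to that matrix. The same holds on a product of copies of $\SL_r$.

If $\lambda/k$ is generic, give $R_{k,\lambda}$ the norm $\|\ \|=\|\ \|_{\lambda/k}$ at each complex embedding. Otherwise use the supremum over the following test points of weight $\lambda/k$. The bundle is trivial, the frames are constant and unitary, and the metric is standard outside fixed discs and radial inside them, with $\chi$ equal to $\lambda/k$ times a fixed function. For these points the logarithm of the norm of $1\in\Theta(\cO^r)$ is bounded.

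All successive minima of $R_{k,\lambda}$ lie between $c^{-k}$ and $c^k$ for a constant $c$. The upper bound follows from finite generation. The lower bound follows from \eqref{liouville} and lemma \ref{extremal}(1), and it is standard for smooth $C_0$ \cite{BC}. Let $\dega R_{k,\lambda}$ be the Arakelov degree, divided in this section and the next by $[K:\Q]$. For a lattice of rank $m$, the usual definitions of this degree agree up to $O(m\log 2m)$. They also agree to this order with minus the sum of the logarithms of the successive minima.

Choose a valuation with one-dimensional leaves on $R_{\overline K}$ which refines the grading. Let $\Gamma=\bigcup\Gamma_k$ be its semigroup and $\Omega$ its Okounkov body. A point $x\in\Omega$ has a weight $a(x)$. Let $\Omega'$ be the set of interior points of generic weight.

This set has full measure. Indeed the spaces of sections for a line with three points have dimension $O(k^{d_0})$, where $d_0=(r-1)(r-2)/2$, and dimension at most one if there is a Pieri point. Meanwhile $N$ grows with exponent $(2g-2)d_0+(3g-3)(r-1)$ in case (I), and $d_0+r-1$ in case (II). So the weights in a hyperplane contribute $o(N)$.

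For $\gamma\in\Gamma$ let $G_a(\gamma)$ be the largest number $G$ such that $\gamma$ is the valuation of a linear combination of integral sections with $\|s\|_a\le e^{-G}$ at all embeddings. This function is superadditive. If $a$ is generic, it is $O(k)$ on the subsemigroup where $\lambda/k$ is near $a$, by lemma \ref{extremal}(3). By \cite[\S3]{WN}, $G_a(\gamma)/k$ converges there to a concave function of $\gamma/k$, locally uniformly on the interior. Applying lemma \ref{extremal}(3) again, we find a bounded continuous function $G$ on $\Omega'$ with
\[
G_{\lambda/k}(\gamma)/k\longrightarrow G(x)\qquad\text{as }k\to\infty,\ \gamma/k\to x\in\Omega'.
\]
The numbers $-G_{\lambda/k}(\gamma)$ are the logarithms of the successive minima. Therefore
\[
h(C_0)=\lim_k\frac1{kN}\sum_\lambda\dega R_{k,\lambda}
\]
exists, and is the mean of $G$. If $C_0$ is smooth then $h(C_0)=h(M)$, by the arithmetic Hilbert--Samuel theorem \cite{Zh}.

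\subsection{Comparison of two curves}

\begin{thm}\label{constant}
In each of the cases (I) and (II), $h(C_0)$ is independent of $C_0$.
\end{thm}
\begin{proof}
If $C_0$ is smooth, we interpret $q$ as local coordinates on $\Mb(\C)$ and a good lift as any local holomorphic extension, and we omit all powers of $q$. The convergence stated after \eqref{gauss} then holds by continuity.

\smallskip\noindent\emph{Step 1. A function on $\Mb(\C)$.}
Over the smooth curves, give $\det\cV_k$ the metric
\[
\|\sigma_1\wedge\dots\wedge\sigma_N\|=\sup|\det(\sigma_i(y_j))|,
\]
where $y_1,\dots,y_N$ run over the flat test points with the prescribed weights. Along an isomonodromic family the form $c_2(E,h_\eps)$ vanishes, so $\cL_k$ is flat by (Q1). Hence the logarithm of the norm of a local section of $\det\cV_k$ is plurisubharmonic.

Near a maximally degenerate curve, take good lifts $\sigma_i$ of a homogeneous basis of $R_k$. Then $q^\mu\sigma_1\wedge\dots\wedge\sigma_N$ generates $\cN_k$ near $q=0$, and its norm is bounded by \eqref{gauss}. Every boundary divisor contains such a curve.

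A plurisubharmonic function defined off a connected smooth divisor, and bounded above near one of its points, is locally bounded above along the whole divisor. To see this in a chart, take the supremum over circles around the divisor. A high sublevel set is then a pseudoconvex family of annuli. The logarithm of the inner radius is plurisubharmonic and equals $-\infty$ on an open set, hence everywhere. It follows that the logarithms of the norms of local generators of $\cN_k$ extend to plurisubharmonic functions, first in codimension one and then on all of $\Mb(\C)$.

Fix Hermitian line bundles on $\Mb$ which form a basis of $\mathrm{Pic}(\Mb)\otimes\Q$. They give $\cN_k$ a smooth metric $\|\ \|_0$. By lemma \ref{small}, its curvature and its arithmetic degree at a fixed $C_0$ are $O(N)$. Put $U_k=\log(\|\ \|/\|\ \|_0)$. Then $dd^c(U_k/N)$ is bounded below independently of $k$. By the compactness of such functions modulo constants, and the submean inequality, the mean of $U_k$ over any fixed small coordinate torus is at least $\sup U_k-O(N)$. We shall prove
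\begin{equation}\label{limit}
\lim_k\frac{\sup U_k}{kN}=-h(C_0).
\end{equation}
The left side does not involve $C_0$, so this gives the theorem.

\smallskip\noindent\emph{Step 2. The lower bound.}
Fix $k$ and a homogeneous $K$-basis $(s_i)$ of $R_k$. At each embedding choose good lifts $\sigma_i$, and put $\delta=q^\mu\sigma_1\wedge\dots\wedge\sigma_N$. For each $\lambda$ choose $\operatorname{rk}R_{k,\lambda}$ of the test points which define the norm of $R_{k,\lambda}$, so as to maximize the determinant $D_\lambda$ of the values of the $s_i$ of weight $\lambda$. Glue these points, with all the $q$ equal. By lemma \ref{extremal}(1), applied in each variable, $\|\delta\|$ is at least the value of $\delta$ at the glued points.

By \eqref{gauss}, the matrix entries for which the section and the point have different weights tend to zero with $q$. In a diagonal block, average over the arguments of the gluing parameters $t$, separately for each point. This leaves the determinant of the leading terms, up to $O(q)$. So $\limsup_{q\to0}\|\delta\|\ge\prod_\lambda D_\lambda$.

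Now average over the embeddings. The $D_\lambda$ compute the degree of $R_k$ up to $O(N\log N)$, and $\det\cV_k|_{C_0}\subset\det R_k$. Hence
\[
\sup U_k\ge-\sum_\lambda\dega R_{k,\lambda}-O(N\log N).
\]

\smallskip\noindent\emph{Step 3. A basis of monomials.}
Fix $\eps>0$ and a compact set $\Omega''\subset\Omega'$ whose interior has all but a fraction $\eps$ of the volume. Choose $\eps'>0$ so that lemma \ref{extremal}(3) applies to any two weights within $2\eps'$ of the weight of a point of $\Omega''$. Cover $\Omega''$ by the interiors of finitely many simplices in $\Omega'$, each with weights varying by less than $\eps'$. We may take their vertices to be $\gamma_j/k_j$, with $\gamma_j\in\Gamma_{k_j}$, and assume that $\gamma_j$ is the valuation of a linear combination of integral sections $s$ satisfying
\begin{equation}\label{smallsections}
\log\|s\|\le-k_j(G(x)-\eps)\qquad\text{for all $x$ in the simplex.}
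\end{equation}
We may also assume that these sections lie in $R'$. For this, start with $\eps/2$, replace $\gamma_j$ by a large multiple and the sections by their products, and use proposition \ref{integral}(2).

For large $k$, each $\gamma\in\Gamma_k$ with $\gamma/k\in\Omega''$ is a sum $\gamma'+\sum m_j\gamma_j$. Here the $\gamma_j$ belong to one simplex containing $\gamma/k$, the $m_j$ are nonnegative integers, and $\gamma'$ lies in a fixed finite subset of $\Gamma$. The corresponding products have distinct valuations, so they are linearly independent. Expanding them, we can select one monomial for each $\gamma$ and keep independence. It is a product of sections satisfying \eqref{smallsections} and of one factor from a fixed finite subset of $R'$.

Complete these monomials to a $K$-basis $(s_i)$ of $R_k$. This takes $O(\eps N)$ further monomials, in a set of generators of $R_K$ which lies in $R'$ and is independent of $\eps$.

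\smallskip\noindent\emph{Step 4. The upper bound.}
Choose good lifts of the finitely many factors that occur. Multiplying them gives good lifts $\sigma_i$ of the $s_i$. We estimate \eqref{gauss} for flat $y$, when all the $|q|$ equal a small number that depends on $\eps$ but not on $k$.

Consider the monomial attached to $\gamma$. If $|a-\lambda/k|\ge\eps'$, the first factor on the right of \eqref{gauss} is at most $|q|^{k\eps'^2/2}$, while the second grows at most exponentially in $k$. Otherwise the main factors of the monomial are controlled by the uniform convergence in \eqref{gauss}, by lemma \ref{extremal}(3) and by \eqref{smallsections}. In both cases, for $|q|$ small enough and $k$ large, \eqref{gauss} is at most $\exp(-k(G(\gamma/k)-4\eps))$. For the remaining monomials it is at most $c^k$, with $c$ independent of $\eps$. So $\delta=q^\mu\sigma_1\wedge\dots\wedge\sigma_N$ satisfies
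\[
\log\|\delta\|\le-kN\big(h(C_0)-O(\eps)\big)+\log N!
\]
on this torus, at every embedding.

By proposition \ref{integral}(1), the value of $\delta$ at $q=0$ is a nonzero integral element of $\cN_k|_{C_0}$. So the average of $\log\|\delta(0)\|_0$ over the embeddings is at least $-O(N)$. By Jensen's inequality the same holds for the mean of $\log\|\delta\|_0$ over the torus. Since $U_k=\log\|\delta\|-\log\|\delta\|_0$, step 1 now gives
\[
\limsup_k\frac{\sup U_k}{kN}\le-h(C_0)+O(\eps).
\]
Together with step 2 this proves \eqref{limit}.
\end{proof}

\section{The line with three marked points}

Apply the construction of section 3.1 to a single line, with all three weights variable. Integration over the fibres of the Okounkov body gives bounded functions $v$ and $h$ on $\cA^3$, continuous at generic weights. They are the limits of
\[
k^{-d_0}\operatorname{rk}R_{k,\lambda}\qquad\text{and}\qquad\frac{\dega R_{k,\lambda}}{k\operatorname{rk}R_{k,\lambda}},
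\]
taken over triples of weights whose sum is in $Q$. We put $h=0$ where $v=0$. Both functions are symmetric, since a permutation of $0,1,\infty$ changes our coordinates only by signs to first order. The same construction applies when the third point is a Pieri point, with $0$ in place of $d_0$.

For a maximally degenerate curve, $R_{k,\lambda}$ is the tensor product of the lattices of the components $X$ of $\widetilde C$. At generic weights its norm agrees with a Hermitian tensor product norm up to a power of $k$. Riemann sums therefore give
\begin{equation}\label{graph}
h(C_0)=\frac{\int\big(\sum_Xh_X\big)\prod_Xv_X}{\int\prod_Xv_X},
\end{equation}
where we integrate over one copy of $\cA$ for each node.

\begin{lemma}\label{unit}
As $c\to0$ we have $h(a,b^*,c)\to0$, uniformly in $b$ and locally uniformly for $a$ in the interior of $\cA$. This also holds if the third point is a Pieri point.
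\end{lemma}
\begin{proof}
Place $a,b^*,c$ at $0,\infty,1$. Give $\cO^r$ a metric which is radial in the standard frame, with $\chi(x)=ax$ for $x\le-2\eps$, with $\chi(x)=bx$ for $x\ge2\eps$, with $\chi=0$ on $[-\eps,\eps]$, and with $\chi'$ bounded. In a small disc around $1$, insert a metric of weight $c$ which is radial in an arbitrary unitary frame. By (Q3) these test points have $\log\|1\|_y=O(\eps)+O_\eps(|c|^2)$. A nonzero integral section restricts to a nonzero integral polynomial in the last frame. So \eqref{liouville} and lemma \ref{extremal}(1) give $\limsup h\le0$.

For the other inequality, choose finitely many primitive integral homogeneous generators of the rational algebra of sections. In a monomial of level $k$ and third weight $kc$, the generators with nonzero third weight occur $O(k|c|)$ times. Each of the other generators takes the value $\pm1$ on $\cO^r$ with the two standard opposite frames, because this configuration has a dense orbit modulo every prime. It therefore has modulus one on $\cK_{(a,a^*,0)}$, where the metric is radial with $\chi(x)=ax$. By the compactness of $\cK$, its modulus on $\cK_{(a,b^*,c)}$ is at most $1+o(1)$. Hence $\liminf h\ge0$.
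\end{proof}

Now take the weights $a,b^*,\eta\omega_1$ at $0,\infty,1$, and put $B_i=b_i+\eta/r$. By the Pieri rule for fusion \cite{GW}, $v=1$ on the region
\begin{equation}\label{interlace}
a_r+1>B_1>a_1>B_2>\dots>B_r>a_r ,
\end{equation}
and $v=0$ outside its closure. Put $\gamma(x)=\Gamma(x)/\Gamma(1-x)$. Let $\Lambda$ be the even function of period one with $\Lambda(x)=\int_0^x\log\gamma$ on $[0,1]$.

\begin{prop}\label{pieri}
On the region \eqref{interlace}, the height $h(a,b^*,\eta\omega_1)$ equals
\[
S(a,B)=\frac12\Big(\sum_{i,j}\Lambda(B_j-a_i)-\sum_{i<j}\big(\Lambda(a_i-a_j)+\Lambda(B_i-B_j)\big)-\Lambda(\eta)\Big).
\]
\end{prop}
\begin{proof}
Consider $\cO^r$ with the standard flag at $0$, the opposite flag at $\infty$, and the line spanned by $\mathbf 1=(1,\dots,1)$ at $1$. This configuration has a dense orbit modulo every prime, so a generator of the lattice of sections takes the value $\pm1$ on it. In particular it is the stable bundle, and $h$ is the function differentiated in lemma \ref{extremal}(2), with $\xi=1$.

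Multiply the flat norm by $|z-1|^{\eta/r}$. The flat sections then satisfy
\[
Y'=-\Big(\frac{A_0}z+\frac{A_1}{z-1}\Big)Y.
\]
Here $A_0$ is upper triangular with diagonal $a$, the matrix $A_0+A_1$ is lower triangular with diagonal $B$, and the image of $A_1$ is spanned by $\mathbf 1$. These conditions force $(A_1)_{ij}=B_j-a_j$, and determine $A_0$.

Let $e^{\beta_i}$ be the norm of the solution at $0$ with exponent $-a_i$ and $Y_i\sim z^{-a_i}$. Let $e^{\beta'_i}$ be the norm of the corresponding solution at $\infty$, with $Y_i\sim z^{-B_i}$. Let $e^{\beta''}$ be the norm of the solution which is $(1-z)^{-\eta}$ times a holomorphic vector with value $\mathbf 1$ at $1$. Lemma \ref{extremal}(2) gives
\begin{equation}\label{dh}
dh=\sum\beta_i\,da_i-\sum\beta'_i\,dB_i+\beta''d\eta .
\end{equation}
Since $\eta=\sum(B_i-a_i)$, the right side does not change if the metric is rescaled.

Put $\vartheta=z\,d/dz$, and
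\[
\phi=\frac1{z-1}\sum_j(B_j-a_j)Y_j,\qquad Z_i=-\phi-\sum_{j\le i}(B_j-a_j)Y_j .
\]
The system becomes
\[
(\vartheta+a_i)Y_i=Z_i,\qquad(\vartheta+B_i)Y_i=Z_{i-1},\qquad Z_0=-\phi,\quad Z_r=-z\phi .
\]
Thus $\phi$ satisfies the hypergeometric equation $\prod(\vartheta+a_i)\phi=\prod(\vartheta+B_i)(z\phi)$. Let $\phi_i=z^{-a_i}(1+\cdots)$ be its solutions at $0$. The solution with norm $e^{\beta_i}$ corresponds to
\begin{equation}\label{coefficient}
-\frac{\prod_{j\le i}(B_j-a_i)}{\prod_{j<i}(a_j-a_i)}\,\phi_i .
\end{equation}

By N\o rlund's formula \cite{No}, the solution
\[
\phi_*=\sum_i\frac{\prod_{j\ne i}\Gamma(a_i-a_j)}{\prod_j\Gamma(a_i-B_j)}\,\phi_i
\]
is $(1-z)^{-\eta-1}/\Gamma(-\eta)$ times a holomorphic function with value one at $1$. So the monodromy at $1$ is a unitary pseudo-reflection along $\phi_*$. The $\phi_i$ are orthogonal. Evaluate the characteristic polynomial of the product of the monodromies at $0$ and $1$ at an eigenvalue of the former. This shows that the component of $\phi_*$ along $\phi_i$ has squared norm
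\[
|\phi_*|^2\,\frac{\prod_j|\sin\pi(a_i-B_j)|}{\sin\pi\eta\,\prod_{j\ne i}|\sin\pi(a_i-a_j)|}.
\]
Normalize the metric by $|\phi_*|^2=\sin(\pi\eta)/\pi$. As $\Gamma(x)^2\sin\pi x=\pi\gamma(x)$, we get
\[
|\phi_i|^2=\prod_j|\gamma(a_i-B_j)|\Big/\prod_{j\ne i}|\gamma(a_i-a_j)|.
\]
The negative arguments here are exactly those matched by a factor of \eqref{coefficient}, and $x^2|\gamma(x)|=1/\gamma(-x)$ for $-1<x<0$. Hence
\[
2\beta_i=\sum_j\Lambda'(a_i-B_j)-\sum_{j\ne i}\Lambda'(a_i-a_j).
\]
The substitution $(z,\phi,a,B)\mapsto(1/z,z\phi,-B,-a)$, with the indices reversed, gives in the same way
\[
-2\beta'_i=\sum_j\Lambda'(B_i-a_j)-\sum_{j\ne i}\Lambda'(B_i-B_j).
\]
Finally the solution with norm $e^{\beta''}$ corresponds to $\Gamma(1-\eta)\phi_*$, so $2\beta''=-\Lambda'(\eta)$. Thus \eqref{dh} says that $dh=dS$. Both functions tend to zero with $\eta$, the first by lemma \ref{unit}.
\end{proof}

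\section{The arithmetic volume}

\subsection{The integral equation}
For $n,a\in\R^r$ put
\[
\Psi_n(a)=i^{-|\Phi^+|}\det(e^{2\pi in_ja_l}),\qquad n_\alpha=\la n,\alpha\ra,\qquad\Delta(n)=\prod_{\alpha\in\Phi^+}n_\alpha .
\]
As $n$ runs over the strictly dominant elements of $P$, the $\Psi_n$ form an orthonormal basis of $L^2(\cA)$, for a suitable normalization of Lebesgue measure. The Verlinde formula gives Witten's expansion \cite{Wi}
\begin{equation}\label{witten}
v(a,b,c)=\sum_nv_n\Psi_n(a)\Psi_n(b)\Psi_n(c),\qquad v_n=\mathrm{const}/\Delta(n).
\end{equation}
Put $H=hv$. Define $w_n$ by letting $v_nw_n$ be the coefficient of $\Psi_n\otimes\Psi_n\otimes\Psi_n$ in $H$.

Kummer's series for $\log\Gamma$ gives
\[
\Lambda(x)=\sum_{m\ge1}f_m(1-\cos2\pi mx),\qquad f_m=\frac{L_m}{\pi^2m^2},\qquad L_m=\log m+\mathrm{const}.
\]
Put $f_{-m}=f_m$, and define
\[
J\Psi_n=-\frac14\sum_{\alpha\in\Phi^+}\ \sum_{m\ne0,-n_\alpha}\frac{mf_m}{m+n_\alpha}\Psi_{n+m\alpha}.
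\]
The matrix of $J$ has zero diagonal, since $|n+m\alpha|\ne|n|$ in each term.

\begin{prop}\label{solve}
For almost all $c$,
\[
\iint H(a,b,c)\,\overline{\Psi_n(a)\Psi_n(b)}\,da\,db=v_n\big(w_n\Psi_n(c)-J\Psi_n(c)\big).
\]
\end{prop}
\begin{proof}
Extend functions on $\mathfrak t$ to $\R^r$ by invariance under diagonal translation. For a real parameter $x$ define
\[
\cP\varphi(a)=\int e^{-2\pi ix\eta}\varphi(B)\,dB,\qquad\widehat\cP\varphi(a)=\int e^{-2\pi ix\eta}S(a,B)\varphi(B)\,dB.
\]
The integrals are over the box \eqref{interlace}, and $\eta=\sum(B_j-a_j)$. A subscript $j$ on an operator will mean that it acts on the $j$-th of three variables.

Apply theorem \ref{constant}, case (II), to the three boundary points of $\Mb_{0,4}$. The three denominators in \eqref{graph} are equal, since each gives the leading term of $N$. So the three numerators are equal. This holds for generic rational weights, and by continuity for almost all weights. Integrating over $\eta$ and using proposition \ref{pieri}, we find that
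\begin{equation}\label{assoc}
\cP_jH+\widehat\cP_jv\quad\text{is independent of }j\in\{1,2,3\}.
\end{equation}

Let $n\in\R^r$ have integral differences. Integrating the determinant $\Psi_n(B)$ column by column gives
\[
\cP\Psi_n=p_n\Psi_n,\qquad p_n=\frac{1-e^{2\pi i(n_1-x)}}{\prod_j2\pi i(x-n_j)} .
\]
As functions of $x$, the $p_n$ are distinct for distinct strictly dominant $n\in P$.

Put $\pi_m(a)=\sum_je^{2\pi ima_j}$. The Fourier series of $\Lambda$ gives
\[
S(a,B)=\frac14\sum_{m\ge1}f_m|\pi_m(B)-\pi_m(a)|^2-\frac12\Lambda(\eta).
\]
The last term contributes a diagonal operator. Let $\epsilon_j$ be the standard basis of $\R^r$, so that $\pi_m\Psi_n=\sum_j\Psi_{n+m\epsilon_j}$. The kernel $|\pi_m(B)-\pi_m(a)|^2$ sends $\Psi_n$ to
\[
\sum_{j,l}\big(p_{n+m\epsilon_j-m\epsilon_l}-p_{n+m\epsilon_j}-p_{n-m\epsilon_l}+p_n\big)\Psi_{n+m\epsilon_j-m\epsilon_l}.
\]
Write $\alpha=\epsilon_j-\epsilon_l$. The terms with $j=l$ or $m=-n_\alpha$ are multiples of $\Psi_n$. In the other terms the coefficient is
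\[
\frac{-m^2p_n}{(x-n_j-m)(x-n_l+m)}=-\frac m{m+n_\alpha}\,(p_{n+m\alpha}-p_n).
\]
Therefore $\widehat\cP=\cP J-J\cP+(\text{a diagonal operator})$. The point is that $J$ does not depend on $x$.

Consider the formal Fourier series $H'=H+(J_1+J_2+J_3)v$. By \eqref{witten}, a diagonal operator has the same effect on $v$ in each of the three variables. So \eqref{assoc} says that $\cP_jH'$ is independent of $j$. Since the $p_n$ are distinct, $H'$ contains only terms $\Psi_n\otimes\Psi_n\otimes\Psi_n$. Their coefficients are $v_nw_n$, because $J$ has zero diagonal. The proposition follows by taking the component of $\Psi_n\otimes\Psi_n$ in the first two variables.
\end{proof}

\begin{prop}\label{weight}
$w_n=W(n)/2\pi^2$.
\end{prop}
\begin{proof}
Let $c\to0$ within a closed cone in the interior of the Weyl chamber. We have $|\Psi_n|\le d_n\Psi_\rho$ on $\cA$, and
\[
\int v(a,b,c)\Psi_\rho(b)\,db=v_\rho\Psi_\rho(a)\Psi_\rho(c).
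\]
As $h$ is bounded, lemma \ref{unit} and dominated convergence show that the left side of proposition \ref{solve} is $o(\Psi_\rho(c))$. Hence
\[
w_n=\lim_{c\to0}J\Psi_n(c)/\Psi_n(c).
\]

Insert $\Lambda'(x)=-\pi i\sum_{m\ne0}mf_me^{2\pi imx}$ in the integrals below and integrate term by term. After reindexing the roots in each term of the determinant $\Psi_n$, we get
\begin{multline*}
\sum_{\alpha\in\Phi}\int_0^{\la\alpha,c\ra}\Lambda'(x)\Psi_n(c-x\alpha)\,dx\\
=\sum_{\alpha\in\Phi^+}\Big(\sum_{m\ne0,-n_\alpha}\frac{mf_m}{m+n_\alpha}(\Psi_{n+m\alpha}+\Psi_n)-n_\alpha f_{n_\alpha}\partial_\alpha\Psi_n\Big)(c).
\end{multline*}
Here $\partial_\alpha$ is the derivative with respect to $n$ in the direction $\alpha$. It comes from the Fourier mode for which the integrand is constant.

The left side is $O(|c|^{|\Phi^+|+1}\log(1/|c|))$, which is $o(\Psi_n(c))$. Also $\partial_\alpha\Psi_n/\Psi_n$ tends to $\partial_\alpha\log\Delta(n)$. Grouping $m$ with $-m$, we obtain
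\[
2\pi^2w_n=\sum_{\alpha\in\Phi^+}\Big(\sum_{m\ge1,\ m\ne n_\alpha}\frac{L_m}{m^2-n_\alpha^2}+\frac{L_{n_\alpha}}{4n_\alpha^2}-\frac{L_{n_\alpha}}{2n_\alpha}\sum_{\beta\in\Phi^+}\frac{\la\alpha,\beta\ra}{n_\beta}\Big).
\]
Now $\sum_{m\ge1,\,m\ne x}(m^2-x^2)^{-1}=3/(4x^2)$ for a positive integer $x$. So the first two terms and the term $\beta=\alpha$ add up to $A(n_\alpha)$.

Two distinct positive roots which are not orthogonal belong to a unique triple $i<j<l$. With $x=n_i-n_j$ and $y=n_j-n_l$, this triple contributes
\[
\frac{L_x}{2y(x+y)}+\frac{L_y}{2x(x+y)}-\frac{L_{x+y}}{2xy}=-B(x,y).\qedhere
\]
\end{proof}

\subsection{Proof of the theorem}
Let $C_0$ be the maximally degenerate curve whose dual graph is a cycle of length $2g-2$ with every second edge doubled. By theorem \ref{constant}, $h(M)=h(C_0)$, and this is given by \eqref{graph}.

Removing a component $X$ leaves a connected curve of genus $g-2$ with three marked points. Integrate $\prod_{X'\ne X}v_{X'}$ over the nodes of that curve. The result is a bounded function of the three weights on $X$, and it is the leading term of the corresponding Verlinde numbers. Its Fourier series is therefore a constant, independent of $X$, times
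\[
\sum_n\Delta(n)^{3-2g}\,\overline{\Psi_n\otimes\Psi_n\otimes\Psi_n}.
\]
By Parseval's formula, each of the $2g-2$ components contributes
\[
\sum_n\Delta(n)^{2-2g}w_n\Big/\sum_n\Delta(n)^{2-2g}
\]
to \eqref{graph}. Since $d_n=\Delta(n)/\Delta(\rho)$, the theorem follows from proposition \ref{weight}.\qed

\subsection{Proof of the corollary}
The function $\log u/(u^2-1)$ is positive and decreasing on $(0,\infty)$, with integral $\pi^2/4$. Hence $0<A(s)\le\pi^2/(4s)$, and $sA(s)\to\pi^2/4$. Similarly
\[
s\sum_{x+y=s}B(x,y)\longrightarrow-\int_0^1\frac{u\log u+(1-u)\log(1-u)}{2u(1-u)}\,du=\frac{\pi^2}6 .
\]
Therefore
\[
W(\rho)=\sum_{s<r}(r-s)\Big(A(s)-\sum_{x+y=s}B(x,y)\Big)\sim\frac{\pi^2}{12}\,r\log r .
\]
The formula
\[
2B(x,y)=\int_0^1\!\!\int_0^1\frac{du\,du'}{(x+y)(ux+u'y)}
\]
shows that $B$ is positive and decreases in each variable. So $W(n)=O(r\log r)$ uniformly in $n$. Finally $\sum_{n\ne\rho}d_n^{-2}\to0$ as $r\to\infty$ \cite{GLM}. This gives the asymptotic formula, uniformly in $g$.

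By the theorem and Minkowski's theorem, for some large $k$ there is a nonzero $s\in R_k$ with $\|s\|\le\exp(-k(h_{g,r}-\eps))$ at all embeddings. Let $Z$ be its divisor. For $\overline E$ as in the statement, $s(E)$ is a nonzero integral element of $\Theta(E)^k$. By lemma \ref{extremal}(1) its Quillen norms are at most $\|s\|$. Hence the Arakelov degree of $\Theta(\overline E)$ is at least $[L:\Q](h_{g,r}-\eps)$. By Deligne's Riemann--Roch theorem \cite{De}, this degree is $\dega\widehat c_2(\overline E)$.\qed

\end{document}
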